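\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\g}{\mathfrak g}
\newcommand{\w}{\mathfrak w}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\se}{\mathsf e}
\newcommand{\sff}{\mathsf f}
\newcommand{\spp}{\mathsf p}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Universality of the double ramification recursion]{Quantum Kodaira--Spencer Gravity and Universality of the Double Ramification Recursion}
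\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every tau-symmetric deformation of the principal hierarchy of a Frobenius manifold, dispersive or quantum, is equivalent to a unique hierarchy of double ramification type, and that this hierarchy is even in the dispersion parameter. We assume neither semisimplicity nor nonzero leading dispersion. For Kodaira--Spencer gravity on a curve, this extends to all loops the equivalence between the Maurer--Cartan equation and the topological recursion relation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Frobenius manifold carries a dispersionless integrable hierarchy, its principal hierarchy. The higher genus invariants of a 2d topological field theory deform and quantize it. In this paper, we find a normal form for all tau-symmetric deformations of this hierarchy, whether or not they come from geometry.

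Our starting point is the work of He, Li, Tang and Yoo \cite{HLTY}. They compactify Kodaira--Spencer gravity (BCOV theory \cite{BCOV,CL}) along a projection
$$
X\times\Sigma\to\Sigma
$$
onto a Calabi--Yau curve. The classical master equation on $\Sigma$ becomes a Maurer--Cartan equation, which they prove equivalent to the genus zero topological recursion relation. They ask what the quantum master equation means for integrability.

We show that, given the string equation, it is equivalent to the recursion
$$
\pa(D-1)G_{k+1,\alpha}=\HH\cdot G_{k,\alpha}.
$$
Here $\HH$ is a single Hamiltonian, the $G_{k,\alpha}$ are densities of all the others, and $D$ counts fields and derivatives. Buryak and Rossi \cite{BR-rec,BR-quantum} derived this recursion from the geometry of the moduli space of curves, for the double ramification (DR) hierarchy \cite{Buryak} of a cohomological field theory (CohFT). Buryak, Dubrovin, Gu\'er\'e and Rossi \cite{BDGR-type} showed that the recursion implies commutativity and tau-symmetry, and called the resulting systems \emph{of DR type}. Our main result, Theorem \ref{thm-main}, is the converse. For every Frobenius manifold it gives a bijection
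$$
\frac{\{\text{tau-symmetric hierarchies}\}}{\text{gauge equivalence}}\ \longleftrightarrow\ \{\text{Hamiltonians of DR type}\},
$$
both classically and at the quantum level. Moreover, a Hamiltonian of DR type has no terms with an odd number of derivatives. So the expansion in genus is itself a consequence of integrability.

The classification of tau-symmetric hierarchies goes back to Dubrovin and Zhang \cite{DZ}, whose axioms also include semisimplicity and a second Hamiltonian structure. For one dependent variable, Dubrovin, Liu, Yang and Zhang \cite{DLYZ} conjectured a standard form and the universality of the Hodge hierarchy. Buryak and Rossi \cite{BR-Riemann} obtained that standard form up to terms of odd order. Hern\'andez Iglesias \cite{HI} proved Hodge universality when the leading dispersion is nonzero. These two results concern classical hierarchies in one variable. Our theorem holds for any number of variables and any dispersion, and it includes quantization. In one variable it removes the odd terms in all cases, which completes the proof of \cite[Conjecture 3.7(1)]{BR-Riemann}.

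This generality is needed for the B-model, since the Frobenius manifold of a compact Calabi--Yau manifold of positive dimension is not semisimple. There the normal form is explicit. It involves one function of the moduli at each loop order in dimension three, and it is one-loop exact in higher dimensions (Corollary \ref{cor-CY}).

We classify solutions on $\Sigma$, and do not carry out the quantum compactification along $X$. Nor do we claim that every Hamiltonian of DR type comes from a CohFT.

Section \ref{sec-2} sets up the formalism and develops two tools, a rigidity lemma and an action of $\mathfrak{sl}_2$. Section \ref{sec-3} proves the theorem and applies it to BCOV theory.

\medskip
\noindent\textbf{Conventions}:
\begin{itemize}
\item The small phase space $H$ is finite-dimensional and purely even, with pairing $(\,,)$ and basis $\OO_\alpha$, where $\OO_1=\one$ is the unit. We write $u=\sum u^\alpha\OO_\alpha$, and $v$ is the coordinate along $\one$.
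\item The potential $F\in\C[[u]]$ begins with cubic terms, solves the WDVV equation, and satisfies $\pa F/\pa v=T:=\frac12(u,u)$. We write $A$ for $H$ with its product at $u=0$. Products of $H$-valued quantities, such as $au^k$, are taken in $A$.
\item The ring $R$ is one of $\C$, $\C[[\eps]]$, $\C[[\hbar]]$, $\C[[\eps,\hbar]]$, and a missing parameter is set to zero. The \emph{order} of $\eps^j\hbar^g$ is $j+2g$.
\end{itemize}

\section{Chiral formalism}\label{sec-2}

This section recalls the local functionals of a free chiral boson and proves the facts about them that we need. A general reference is \cite{Kac}.

\subsection{Local functionals}
Let $u^\alpha_s=\pa^su^\alpha$, and write also $u'=\pa u$, $v'=\pa v$. Let $V$ be the space of power series in the parameters of $R$ with coefficients in $\C[[u]][u^\alpha_s:s\ge1]$. A monomial of order $o$ with $n$ fields and $m$ derivatives has
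$$
\text{degree } m-o,\qquad \text{weight } n+m.
$$
The operator $D$ multiplies a monomial by its weight. In a fixed degree, $V$ is the product of its weight spaces, and these are finite-dimensional.

Wick's theorem, with contraction $\hbar(a,b)/(z-w)^2$ between $(a,u(z))$ and $(b,u(w))$, defines products
$$
P_{(n)}Q=\hbar^{-1}\Res_{z=w}(z-w)^nP(z)Q(w),\qquad P,Q\in V,\quad n\ge0.
$$
A term with $r$ contractions carries $\hbar^{r-1}$, so the products make sense at $\hbar=0$. They satisfy the standard identities
\begin{equation}\label{eq-vertex}
(\pa P)_{(n)}=-nP_{(n-1)},\quad [P_{(0)},Q_{(n)}]=(P_{(0)}Q)_{(n)},\quad P_{(0)}Q+Q_{(0)}P\in\pa V.
\end{equation}

\begin{defn}
The Lie algebra of \emph{local functionals} is $\g=V/(\pa V+R)$. The class $X=\oint P$ acts on $V$ by $X\cdot Q=P_{(0)}Q$, and $[X,\oint Q]=\oint X\cdot Q$. When $R=\C$ we write $\g_0$.
\end{defn}

The action commutes with $\pa$. If $X$ has degree $d$ and weight $w$, it raises degree by $d+1$ and weight by $w-1$. Linear functionals act by zero, and
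$$
X\cdot u=\pa\,\frac{\delta X}{\delta u},
$$
where the pairing is used to regard $\delta X/\delta u$ as $H$-valued. At $\hbar=0$ this is the usual Hamiltonian flow. A functional vanishes if and only if its variational derivative does.

Put $\beta=(\one,u)$, $\spp=\pa/\pa v$ and $\se=\pa/\pa v'$. A direct computation gives
\begin{equation}\label{eq-modes}
\beta_{(1)}=\spp,\quad \beta_{(2)}=2\se,\quad T_{(0)}=\pa,\quad T_{(1)}=D,\quad [\se,\pa]=\spp .
\end{equation}
Each $\pa/\pa u^\alpha$ is a derivation of the products and acts on $\g$. The operator $\spp$ is surjective.

\subsection{Hierarchies}
Let $c_{\mu\nu}^\sigma(u)$ be the structure constants defined by $F$. Define
$$
\theta_{-1,\alpha}=(\OO_\alpha,u),\qquad
\frac{\pa^2\theta_{k+1,\alpha}}{\pa u^\mu\pa u^\nu}=\sum_\sigma c_{\mu\nu}^\sigma\frac{\pa\theta_{k,\alpha}}{\pa u^\sigma},\qquad \theta_{k+1,\alpha}=O(u^2).
$$
Then $\theta_{k,\alpha}$ begins with $(\OO_\alpha,u^{k+2})/(k+2)!$. We have $\theta_{0,1}=T$, and $\spp\theta_{k,\alpha}=\theta_{k-1,\alpha}$ for $k\ge0$. The functionals $\oint\theta_{k,\alpha}$ commute in $\g_0$ and form the principal hierarchy \cite{DZ,HLTY}.

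\begin{defn}
A \emph{hierarchy} is a commuting family $\HH_{k,\alpha}\in\g$, $k\ge-1$, of degree $0$, whose terms of order zero are $\oint\theta_{k,\alpha}$, with $\HH_{-1,\alpha}=\oint\theta_{-1,\alpha}$. Two hierarchies are \emph{gauge equivalent} if they differ by $e^{\ad K}$ for some $K\in\g$ of degree $-1$.

A hierarchy is \emph{tau-symmetric} if it has densities $h_{k,\alpha}$ of degree $0$ with
\begin{equation}\label{eq-tau}
\HH_{l,\mu}\cdot h_{k-1,\alpha}=\HH_{k,\alpha}\cdot h_{l-1,\mu},\qquad k,l\ge0.
\end{equation}
It satisfies the \emph{string equation} if $\spp\HH_{k,\alpha}=\HH_{k-1,\alpha}$ for $k\ge0$.
\end{defn}

An element of degree $-1$ has positive order, so gauge transformations form a group. They act on densities too, and preserve tau-symmetry. The string equation implies tau-symmetry \cite{BDGR-tau}. Indeed, take $h_{k-1,\alpha}=\delta\HH_{k,\alpha}/\delta v$. Then $\pa h_{k-1,\alpha}=\HH_{k,\alpha}\cdot\beta$, and \eqref{eq-tau} follows from commutativity.

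\begin{rmk}
For $R=\C[[\eps]]$ one may also deform the Poisson bracket. By \cite{Getzler}, a Miura transformation restores the constant bracket, and the Miura transformations close to the identity that preserve it are our gauge transformations. So nothing is lost by fixing the bracket.
\end{rmk}

\subsection{A rigidity lemma}
Let $\B=\C[u^\alpha_s:s\ge0][1/v']$. The \emph{transverse degree} of a monomial is its degree in the variables $u^\alpha_s$ with $\alpha\ne1$. Let $\widehat\B$ be the completion for this grading. Then $u'$ is invertible in $A\otimes\widehat\B$.

For $f\in A[t]$, let $\xi_f$ be the continuous derivation of $\widehat\B$ that commutes with $\pa$ and satisfies
$$
\xi_fu=f(u)u'.
$$
For $f=\OO_\alpha t^k/k!$ this is the classical flow of the leading term of $\theta_{k,\alpha}$.

\begin{lem}\label{lem-rigid}
Let $Y\in A\otimes\widehat\B$ have $m$ derivatives in every term, and suppose that $(f(u)u',Y)\in\pa\widehat\B$ for all $f\in A[t]$. If $m\ne0$, or if $Y$ has no term of transverse degree zero, then $Y=0$.
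\end{lem}

\begin{proof}
Suppose $Y\neq0$. Let $y_0\in\B$ be a nonzero component of its part of lowest transverse degree. Then $f(v)v'y_0\in\pa\B$ for all $f\in\C[t]$. In particular $v'y_0=\pa y_1$, where $y_1$ has the same number of derivatives and the same transverse degree as $y_0$. Integrating $f(v)\pa y_1$ by parts shows that $y_1$ has the same property as $y_0$. We obtain nonzero elements $y_j$ with $v'y_j=\pa y_{j+1}$.

Let $r_j$ be the highest order of a derivative occurring in $y_j$, with $r_j=0$ if there is none. Then $r_{j+1}+1\le\max(r_j,1)$, so $r_j=0$ for large $j$. Hence $m=0$. For large $j$, the equation $v'y_j=\pa y_{j+1}$ then shows that $y_{j+1}$ depends only on $v$. So the transverse degree is zero as well, a contradiction.
\end{proof}

\begin{prop}\label{prop-complete}
If $K\in\g_0$ commutes with every $\oint\theta_{k,\alpha}$, then it is a possibly infinite linear combination of them. In particular it has no terms with derivatives.
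\end{prop}

\begin{proof}
We may assume that $K\neq0$ has $m$ derivatives in every term. Let $K_n$ be its part with the least number $n$ of fields. Then $\xi_fK_n=0$ in $\g_0$ for all $f$. Lemma \ref{lem-rigid}, applied to $Y=\delta K_n/\delta u$, gives $m=0$.

Let $a$ be the value of $Y$ at $u=\one$. Since $(f(u)u',au^{n-1})$ is a total derivative, the lemma also applies to $Y-au^{n-1}$, which must vanish. So $K_n=\oint(a,u^n)/n$ is the leading term of a combination of the $\oint\theta_{n-2,\alpha}$. Subtract this combination and repeat.
\end{proof}

\begin{cor}\label{cor-low}
In every hierarchy $\HH_{0,1}=\oint T$, and all terms of $\HH_{1,1}-\oint\theta_{1,1}$ have weight at least $4$.
\end{cor}

\begin{proof}
The element $\oint T$ is central in $\g$. If $\HH_{0,1}-\oint T$ were nonzero, a coefficient of lowest order would contain derivatives and commute with the principal hierarchy. This contradicts Proposition \ref{prop-complete}.

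A nonzero functional with derivatives has at least two fields. So the only possible term of weight less than $4$ in $\HH_{1,1}-\oint\theta_{1,1}$ is $\eps\oint\omega(u,u')$, with $\omega$ a skew form. The coefficient of $\eps$ in the weight $4$ part of $[\HH_{0,\alpha},\HH_{1,1}]$ is $2\oint\omega(\OO_\alpha u',u')$. Therefore $\omega(ab,b)=0$ for all $a,b\in A$. Every invertible $b$ lies in the kernel of $\omega$, so $\omega=0$.
\end{proof}

\subsection{An action of $\mathfrak{sl}_2$}
Let $W\subset V$ be the kernel of $\spp$, and let $\w$ be its image in $\g$.

\begin{lem}\label{lem-w}
\begin{enumerate}
\item If $X\in\g$ has weight at least $2$ and $\spp X=0$, then $X\in\w$.
\item The operator $\se$ descends from $W$ to $\w$.
\item For $X\in\w$, we have $\se X=0$ if and only if $\delta X/\delta v\in\pa^2V$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $X=\oint P$ with $P$ of weight at least $2$. Then $\spp P=\pa\spp Q$ for some $Q$, and $P-\pa Q\in W$.

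(2) If $\pa Q\in W$, then $\spp Q\in R$. Hence $\se\pa Q=\pa\se Q+\spp Q$ vanishes in $\g$.

(3) For $P\in W$ we have $\delta P/\delta v\equiv-\pa\se P$ modulo $\pa^2V$.
\end{proof}

\begin{defn}
A functional $\HH$ of degree $0$ and weight at least $3$ is \emph{normalized} if $\delta\HH/\delta v\in T+\pa^2V$.
\end{defn}

For example, $\oint\theta_{1,1}$ and its cubic term are normalized. Let $\HH$ be normalized, and let $\sff$ be its action. By \eqref{eq-vertex},
$$
[\beta_{(n)},\sff]=-(\sff\beta)_{(n)}=n\Big(\frac{\delta\HH}{\delta v}\Big)_{(n-1)}.
$$
Elements of $\pa^2V$ do not contribute for $n=1,2$. So \eqref{eq-modes} gives
\begin{equation}\label{eq-sl2}
[\spp,\sff]=\pa,\qquad[\se,\sff]=D.
\end{equation}
These relations have no corrections in $\eps$ or $\hbar$.

\begin{prop}\label{prop-sl2}
The operator $\sff$ preserves $\w$. In each degree, $\se\sff$ is bijective on the part of $\w$ of weight at least $2$.
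\end{prop}

\begin{proof}
Let $P\in W$. By \eqref{eq-sl2}, $\sff P-\pa(vP)$ lies in $W$, and
$$
\se\big(\sff P-\pa(vP)\big)=\sff\se P-\pa(v\,\se P)+(D-1)P.
$$
Thus $\sff$ preserves $\w$, and $[\se,\sff]=D-1$ on $\w$.

Let $\sff_2$ be the part of $\sff$ that raises weight by $2$. The other parts raise it by more. On the finite-dimensional space $\w_{d,w}$ of degree $d$ and weight $w$, we have
$$
\se\sff_2=\sff_2\se+w-1.
$$
The nonzero eigenvalues of $\sff_2\se$ on $\w_{d,w}$ are eigenvalues of $\se\sff_2$ on $\w_{d-1,w-2}$. Also $\w_{d,w}=0$ for $w\le0$. By induction on $w$, the eigenvalues of $\se\sff_2$ on $\w_{d,w}$ are integers that are at least $w-1$. So in weights at least $2$, the operator $\se\sff$ is triangular with invertible diagonal blocks.
\end{proof}

\begin{rmk}
This action is analogous to the Lefschetz action of $\mathfrak{sl}_2$ on tautological classes of a Jacobian studied by Polishchuk \cite{Polishchuk}.
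\end{rmk}

\section{Dispersive and Quantum Integrable Hierarchy}\label{sec-3}

In this section we derive the DR recursion from commutativity and tau-symmetry. We then return to the Maurer--Cartan equation of Kodaira--Spencer gravity.

\subsection{Double ramification recursion via commutativity}

\begin{defn}[\cite{BDGR-type}]
Let $\HH$ be a normalized functional whose term of order zero is $\oint\theta_{1,1}$. It is \emph{of DR type} if there are $G_{k,\alpha}\in V$ with $G_{-1,\alpha}=(\OO_\alpha,u)$ and
\begin{equation}\label{DR}
\pa(D-1)G_{k+1,\alpha}=\HH\cdot G_{k,\alpha},\qquad k\ge-1.\tag{DR}
\end{equation}
\end{defn}

We always take $G_{k+1,\alpha}$ of weight at least $2$. It is then unique, has degree $0$, and has weight at least $k+3$. It exists exactly when $[\HH,\oint G_{k,\alpha}]=0$. So being of DR type is an explicit system of polynomial equations on the coefficients of $\HH$. With $G_{-2,\alpha}=(\OO_\alpha,\one)$, equation \eqref{DR} also holds for $k=-2$.

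We use normal ordering on the plane. After rescaling $\hbar$, our formalism is the top degree part of that of \cite{BR-quantum,BDGR-type}, where normal ordering is on the circle.

\begin{eg}[Quantum dispersionless KdV]
Let $H=\C$ and $\HH=\oint v^3/6$. The recursion gives
$$
G_0=\frac{v^2}2,\qquad G_1=\frac{v^3}6+\frac{\hbar}{24}v'',\qquad G_2=\frac{v^4}{24}+\frac{\hbar}{24}vv''.
$$
The variable $v'$ does not appear. This holds in general, and it is the key to the proof below.
\end{eg}

\begin{thm}\label{thm-main}
Let $F$ be the potential of any Frobenius manifold.
\begin{enumerate}
\item If $\HH$ is of DR type, then $\HH_{k,\alpha}=\oint G_{k,\alpha}$ is a hierarchy that satisfies the string equation, and $\HH_{1,1}=\HH$.
\item Every tau-symmetric hierarchy is gauge equivalent to exactly one hierarchy of this form.
\item A Hamiltonian of DR type and its densities $G_{k,\alpha}$ are even in $\eps$.
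\end{enumerate}
\end{thm}

Part (1) is due to \cite{BDGR-type}, and we give a short proof in our conventions. Part (3) is proved in the next subsection.

Call a hierarchy \emph{normal} if it satisfies the string equation and $\HH_{1,1}$ is normalized. We write $\sff_0$ for the action of $\oint\theta_{1,1}$ over $R=\C$, applied to each coefficient separately.

\begin{prop}\label{prop-gauge}
Every tau-symmetric hierarchy is gauge equivalent to a normal one.
\end{prop}

\begin{proof}
Up to a constant, $h_{-1,1}=\beta+\pa r$ with $r$ of degree $-1$. A gauge transformation by $K$ of order $o$ changes $\oint r$ by $\oint\delta K/\delta v=\spp K$, up to terms of higher order. Since $\spp$ is surjective, we can remove $\oint r$ order by order. Then $h_{-1,1}=\beta+\pa^2\Phi$ for some $\Phi$. By Corollary \ref{cor-low}, $\HH_{0,1}$ acts as $\pa$. So \eqref{eq-tau} with $(l,\mu)=(0,1)$ gives
$$
h_{k-1,\alpha}=\frac{\delta\HH_{k,\alpha}}{\delta v}+\pa(\HH_{k,\alpha}\cdot\Phi)+\text{const}.
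$$
Applying $\oint$ yields the string equation.

Now $X=\HH_{1,1}-\oint\theta_{1,1}$ is killed by $\spp$ and has weight at least $4$. So $X\in\w$, and $\se X$ has weight at least $2$. Let $Z$ be the part of $\se X$ of lowest order $o$. Proposition \ref{prop-sl2} over $\C$ provides $K\in\w$ of order $o$ and degree $-1$ with $\se\sff_0K=Z$. The transformation $e^{\ad K}$ commutes with $\spp$, so it preserves the string equation. It replaces $X$ by $X-\sff_0K$, up to terms of order greater than $o$. Repeating this step, we reach $\se X=0$. By Lemma \ref{lem-w}(3), $\HH_{1,1}$ is then normalized.
\end{proof}

\begin{prop}\label{prop-key}
In a normal hierarchy, $\HH=\HH_{1,1}$ is of DR type and $\HH_{k,\alpha}=\oint G_{k,\alpha}$.
\end{prop}

\begin{proof}
Fix $\alpha$ and drop it from the notation. We construct the $G_k$ by induction, together with the properties
\begin{equation}\label{eq-ind}
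\oint G_k=\HH_k,\qquad \spp G_k=G_{k-1},\qquad \se G_k=0.
\end{equation}
These hold for $k=-1$. Assume them for $k$. Since $[\HH,\HH_k]=0$, the density $G_{k+1}$ exists.

Apply $\spp$ to \eqref{DR}. By \eqref{eq-sl2} and the previous step of the recursion,
\begin{equation}\label{eq-string}
\pa D\,\spp G_{k+1}=\sff G_{k-1}+\pa G_k=\pa D\,G_k.
\end{equation}
Hence $\spp G_{k+1}=G_k$. Now apply $\se$ to \eqref{DR}. We get
$$
\pa(D+1)\se G_{k+1}+DG_k=DG_k.
$$
So $\se G_{k+1}$ is constant. It vanishes by weight if $k\ge0$. It also vanishes for $k=-1$, because the weight $3$ part of $\HH$ has no derivatives by Corollary \ref{cor-low}.

It remains to show that $\Delta=\oint G_{k+1}-\HH_{k+1}$ is zero. It has weight at least $2$, and $\spp\Delta=0$ by the string equation. Thus $\Delta\in\w$. Since $\HH_{k+1}$ commutes with $\HH$, we have $\sff\Delta=\oint\sff G_{k+1}$. To apply $\se$ we need a representative in $W$. Put
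$$
Y=\int_0^vDG_{k+1}\,dv,\qquad\text{so that}\quad\spp Y=DG_{k+1},\quad\se Y=0.
$$
As in \eqref{eq-string}, $\spp\sff G_{k+1}=\pa DG_{k+1}$. Therefore $\sff G_{k+1}-\pa Y\in W$, and
$$
\se(\sff G_{k+1}-\pa Y)=DG_{k+1}-\spp Y=0.
$$
So $\se\sff\Delta=0$, and Proposition \ref{prop-sl2} gives $\Delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}(1)]
The computation \eqref{eq-string} uses only \eqref{DR} and \eqref{eq-sl2}, so $\spp G_{k,\alpha}=G_{k-1,\alpha}$. By Lemma \ref{lem-w} and Proposition \ref{prop-sl2}, a functional of a given degree and of weight at least $2$ vanishes if both $\spp$ and $\sff$ kill it.

Consider $[\oint G_{k,\alpha},\oint G_{l,\mu}]$. It is killed by $\sff$, and by induction on $k+l$ it is killed by $\spp$. So it vanishes. The same argument applies to $\oint G_{1,1}-\HH$, because $G_{0,1}\in T+\pa^2V$ and $\spp\HH=\oint T$. Finally, the principal hierarchy is normal over $\C$. So Proposition \ref{prop-key} identifies the term of order zero in $\oint G_{k,\alpha}$ with $\oint\theta_{k,\alpha}$.
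\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}(2)]
Existence follows from Propositions \ref{prop-gauge} and \ref{prop-key}. For uniqueness, let $e^{\ad K}$ take a normal hierarchy $\HH_{k,\alpha}$ to another normal hierarchy. We discard the linear terms of $K$, which act trivially. Let $K_o$ be the part of $K$ of lowest order $o$. The two string equations imply that the coefficients of $\spp K_o$ commute with the principal hierarchy.

If $o>1$, these coefficients contain derivatives, so $\spp K_o=0$ by Proposition \ref{prop-complete}. If $o=1$, then $\spp K_1=\eps\sum c_{k,\alpha}\oint\theta_{k,\alpha}$. In that case we precompose with
$$
\exp\ad\Big(-\eps\sum c_{k,\alpha}\HH_{k+1,\alpha}\Big).
$$
The sum converges because $\HH_{k+1,\alpha}$ has weight at least $k+3$. This transformation fixes the first hierarchy and makes $\spp K_1=0$.

In both cases $K_o\in\w$. The two normalizations give $\se\sff_0K_o=0$, so $K_o=0$. Hence $K$ can be taken to be zero.
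\end{proof}

\begin{cor}\label{cor-form}
Let $\HH$ be of DR type.
\begin{enumerate}
\item There are $c\in R$ and a density $P$ independent of $v$ and $v'$ such that $\HH=\oint\big(\theta_{1,1}+c\,(v')^2+P\big)$.
\item Every local functional that commutes with the hierarchy is a possibly infinite $R$-linear combination of the $\HH_{k,\alpha}$.
\item The densities satisfy
\begin{equation}\label{TRR}
\pa\,\frac{\pa G_{k+1,\alpha}}{\pa u^\mu}=\HH_{0,\mu}\cdot G_{k,\alpha}.\tag{TRR}
\end{equation}
\end{enumerate}
\end{cor}

\begin{proof}
(1) Write $\HH-\oint\theta_{1,1}=\oint Q$ with $Q\in W$. By Lemma \ref{lem-w}(3), $\se Q$ lies in $W\cap(\pa V+R)=\pa W+Rv'+R$. As $\se$ is surjective on $W$, we can write $\se Q=\pa\se S+2cv'+c_0$ with $S\in W$. Take $P=Q-\pa S-c(v')^2-c_0v'$.

(2) Apply Proposition \ref{prop-complete} order by order.

(3) This is the second recursion of \cite{BR-rec,BDGR-type}. Write $\pa_\mu=\pa/\pa u^\mu$, and let $\mathsf h$ be the action of $\HH_{0,\mu}$. Equation \eqref{DR} for $k=-1$ gives $\pa_\mu\HH=(D-1)\HH_{0,\mu}$. Hence $[\pa_\mu,\sff]=[D,\mathsf h]$. The claim is trivial for $k=-2$. Assume it for $k-1$, and apply $\pa\pa_\mu$ to $(D-2)\pa G_{k+1}=\sff G_k$. We find
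$$
(D-2)\pa\,(\pa\pa_\mu G_{k+1})=\mathsf h\sff G_{k-1}+[D,\mathsf h]\pa G_k=(D-2)\pa\,(\mathsf hG_k).
$$
The operator $(D-2)\pa$ is injective in weights at least $2$.
\end{proof}

\subsection{Genus expansion}
We now prove that odd orders do not occur. We trivialize a hypothetical odd term after inverting $v'$, as in the quasi-triviality theorem of Liu and Zhang \cite{LZ}. We then remove the poles using the local involution at a critical point of $v$. This second step is modeled on the role of that involution in topological recursion \cite{EO}.

\begin{proof}[Proof of Theorem \ref{thm-main}(3)]
By \eqref{DR} it is enough to treat $\HH$. Suppose that $\HH$ has a term of odd order, and let $m$ be the least such order. Then the $G_{k,\alpha}$ have no terms of odd order less than $m$.

\smallskip\noindent\emph{Step 1: a cocycle.}
Fix a monomial $\eps^j\hbar^g$ of order $m$ with nonzero coefficient in $\HH$. Let $w+3$ be the lowest weight in this coefficient. We have $w\ge1$ by Corollary \ref{cor-low}. By \eqref{DR}, the coefficient of the same monomial in $G_{k,\alpha}$ has weight at least $w+k+2$. Write its part of weight $w+k+2$ as $(\OO_\alpha,\gamma_k)$. Then $\gamma_k$ is an $A$-valued polynomial with $m$ derivatives, $\spp\gamma_k=\gamma_{k-1}$, and $\gamma_{-1}=0$.

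Define a linear map $c\colon A[t]\to\g_0$ by $c(at^k/k!)=\oint(a,\gamma_k)$. Take the coefficient of our monomial in $[\HH_{k,\alpha},\HH_{l,\mu}]=0$, and then its part of lowest possible weight. This gives
\begin{equation}\label{eq-cocycle}
\xi_fc(h)=\xi_hc(f),\qquad f,h\in A[t].
\end{equation}
Since $\HH=\oint G_{1,1}$ is normalized, $c(t)$ is a nonzero element of $\w$ with $\se c(t)=0$.

\smallskip\noindent\emph{Step 2: a rational primitive.}
Put $\rho_k=\sum_{i=0}^k(-u)^i\gamma_{k-i}/i!$. Then $\spp\rho_k=0$ and
$$
c(f)=\oint\sum_k\big(f^{(k)}(u),\rho_k\big).
$$
A monomial of $\rho_k$ has $w+k+2-m$ fields. At most $m$ of them are derivatives of $v$, and $v$ itself is absent. So the transverse degree of $\rho_k$ tends to infinity, and
$$
E=\sum_{k\ge0}\big(-(u')^{-1}\pa\big)^k\big((u')^{-1}\rho_k\big)
$$
converges in $A\otimes\widehat\B$. It has $m-1$ derivatives and weight $w$, and $\spp E=0$. Integration by parts gives
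\begin{equation}\label{eq-E}
\big(f(u)u',E\big)\equiv\sum_k\big(f^{(k)}(u),\rho_k\big)\pmod{\pa\widehat\B}.
\end{equation}

We have $\xi_f(h(u)u')=\pa\big(h(u)f(u)u'\big)$. Hence, modulo $\pa\widehat\B$, the two sides of \eqref{eq-cocycle} are represented by
$$
\big(h(u)u',\ \xi_fE-f(u)\pa E\big)\qquad\text{and}\qquad\Big(h(u)u',\ \frac{\delta c(f)}{\delta u}\Big).
$$
As $h$ is arbitrary and $m\neq0$, Lemma \ref{lem-rigid} gives
\begin{equation}\label{eq-Lie}
\xi_fE-f(u)\pa E=\frac{\delta c(f)}{\delta u}.
\end{equation}

\smallskip\noindent\emph{Step 3: there are no poles.}
Substitute
$$
u=\frac{z^2}2\one+\phi(z),\qquad\phi(z)=\sum_{s\ge0,\,\alpha}\phi^\alpha_sz^s\OO_\alpha,
$$
and expand in the formal variables $\phi_s^\alpha$. In each degree in $\phi$, an element of $\widehat\B$ becomes a Laurent series in $z$. The operator $\pa$ becomes $d/dz$. The derivation $\xi_f$ becomes a formal vector field in $\phi$, whose constant term is translation by $zf(z^2/2)$. These translations span the odd polynomials.

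Suppose that $E$ has a pole at $z=0$. Let $n$ be the least degree in $\phi$ in which it has one, and let $E_n^-$ be the polar part in that degree. We make three observations.
\begin{itemize}
\item The right side of \eqref{eq-Lie} has no pole. Taking polar parts in degree $n-1$ shows that $E_n^-$ does not depend on the odd part of $\phi$.
\item The right side of \eqref{eq-E} has no pole. Taking residues in degree $n$ gives $\Res_{z=0}\big(zf(z^2/2),E_n^-\big)=0$ for all $f$. So $E_n^-$ is odd in $z$.
\item The number $m-1$ of derivatives in $E$ is even. So $E$ is even in $z$ whenever $\phi$ is even.
\end{itemize}
Together they force $E_n^-=0$. Thus $E$ has no pole.

Now let $y=Q/(v')^r$ be a component of $E$ of fixed transverse degree, with $Q$ a polynomial and $r\ge1$. The substitution respects transverse degree, so $y$ has no pole. Set $z=0$ and $\phi_1^1=0$ in $Q=(v')^ry$. Then $v'$ becomes zero and the other jet variables remain independent. So $v'$ divides $Q$. It follows that every component of $E$ is a polynomial. Since $E$ has weight $w$, it is itself a polynomial.

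\smallskip\noindent\emph{Step 4: conclusion.}
The variational derivative kills $\pa\widehat\B$. So \eqref{eq-E} now gives $c(f)=\oint(f(u)u',E)$ in $\g_0$. Let $\ell$ be the linearization of $E$, and $\ell^*$ its formal adjoint. Then
$$
\xi_fE=\ell\big(f(u)u'\big),\qquad\frac{\delta c(f)}{\delta u}=\ell^*\big(f(u)u'\big)-f(u)\pa E.
$$
By \eqref{eq-Lie}, the operator $\ell-\ell^*$ kills every $f(u)u'$. At a jet where $u'$ is invertible, any finite jet of $f(u)u'$ can be prescribed by the choice of $f$. Therefore $\ell=\ell^*$.

By the Helmholtz criterion \cite[Chapter 5]{Olver}, a differential polynomial with self-adjoint linearization is a variational derivative. So $E=\delta K/\delta u$, with $K\in\g_0$ of weight $w+1\ge2$. Since $\spp E=0$, we have $K\in\w$. Finally $c(t)=\xi_tK$, and $\xi_t$ is the action of the normalized functional $\oint(\one,u^3)/6$. As $\se c(t)=0$, Proposition \ref{prop-sl2} gives $K=0$. This contradicts $c(t)\ne0$.
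\end{proof}

\begin{eg}[The standard form]
Take $H=\C$ and $R=\C[[\eps]]$. By \cite[Theorem 3.8]{BR-Riemann}, a unique normal Miura transformation brings a tau-symmetric hierarchy to a form with constant bracket, $h_{-1}=v$, and
$$
\HH_{1}=\oint\Big(\frac{v^3}6+a\eps^2(v')^2+\sum_{k\ge4}\eps^kP_k(v'',v''',\dots)\Big).
$$
Such a hierarchy is normal in our sense. By Proposition \ref{prop-key} and Theorem \ref{thm-main}(3), the terms with odd $k$ vanish, whether or not $a=0$. This proves \cite[Conjecture 3.7(1)]{BR-Riemann}, the standard form assertion of \cite[Conjecture 6.1]{DLYZ}.
\end{eg}

\subsection{Maurer--Cartan equation of BCOV theory}
The $H$-valued BCOV theory on a curve \cite{HLTY} has even fields $b^\alpha_k$ and odd fields $\eta^\alpha_k$ for $k\ge0$, with $b_0=u$. Its differential is
$$
\delta b^\alpha_{k+1}=\pa\eta^\alpha_k,\qquad \delta b_0^\alpha=\delta\eta^\alpha_k=0.
$$
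Let $\Xi^p$ be the space of local functionals of these fields over $R$ that have $p$ factors $\eta$ and degree $p-1$. We contract only the field $b_0$, and put $\{X,Y\}=-[X,Y]$. This makes $\Xi$ a dg Lie algebra, whose bracket in order zero is that of \cite{HLTY}. The classical interaction is
$$
I=\sum_{k,\alpha}\oint\eta^\alpha_k\,\frac{\pa\mathbf F_0}{\pa b^\alpha_k},
$$
where $\mathbf F_0$ is the genus zero potential with descendants.

\begin{defn}
A \emph{deformation} of $I$ is an element $\mathcal I\in\Xi^1$ that equals $I$ in order zero and satisfies
\begin{equation}\label{MC}
\delta\mathcal I+\tfrac12\{\mathcal I,\mathcal I\}=0.\tag{MC}
\end{equation}
The gauge group is $\exp\Xi^0$.
\end{defn}

For $R=\C[[\hbar]]$, the condition $\mathcal I\in\Xi^1$ says that the $g$-loop term is linear in $\eta$ and has $2g$ derivatives. Li \cite{Li} showed that \eqref{MC} is the form taken by the renormalized quantum master equation for a chiral interaction, and solved it for $H=\C$.

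The \emph{stationary sector} is the locus where $b_k=0$ for $k>0$ and the $\eta_k$ are constant. There a deformation restricts to $\sum\eta^\alpha_k\HH_{k,\alpha}$, and \eqref{MC} says that the $\HH_{k,\alpha}$ form a hierarchy.

\begin{prop}\label{prop-stat}
Restriction to the stationary sector is a bijection from gauge classes of deformations of $I$ to gauge classes of hierarchies.
\end{prop}

\begin{proof}
Restriction is a surjective map of dg Lie algebras. Let $N$ be its kernel. Let $J$ be the ideal of densities generated by all $\pa^sb^\alpha_{k+1}$ and $\pa^{s+1}\eta^\alpha_k$. The differential matches these generators in pairs, so $J$ is acyclic. Since $\pa$ is injective on $J$, the quotient $J/\pa J$ is acyclic too.

The map $J/\pa J\to N$ is surjective on terms with one derivative and bijective on terms with at least two. In positive order, a term of $N^p$ has at least $p$ derivatives. Hence $H^1(N,\delta)=H^2(N,\delta)=0$ in each positive order. The classical bracket with $I$ increases the number of fields, so the same vanishing holds for $\delta+\{I,-\}$.

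The obstructions to lifting a hierarchy, order by order, lie in $H^2$. The obstructions to identifying two lifts by $\exp N^0$ lie in $H^1$. Gauge transformations of hierarchies lift to $\exp\Xi^0$, which finishes the proof.
\end{proof}

We say that a gauge class of deformations satisfies the string equation if the stationary Hamiltonians of some member do. Theorem \ref{thm-main} and Proposition \ref{prop-stat} give the following.

\begin{thm}\label{thm-BCOV}
The gauge classes of deformations of $I$ that satisfy the string equation are in bijection with the Hamiltonians of DR type. The densities attached to each class satisfy \eqref{TRR}.
\end{thm}

In order zero, \eqref{TRR} is the genus zero topological recursion relation on the small phase space. So Theorem \ref{thm-BCOV} is the all-loop counterpart of the equivalence proved in \cite{HLTY}.

\subsection{B-model interpretation}
Let $R=\C[[\hbar]]$. Give $u^\alpha_s$ the \emph{charge} $1-q_\alpha$, where $q_1=0$, and suppose that $F$ has charge $3-d$. Give $\hbar$ the charge $2-d$. A hierarchy is \emph{homogeneous} if $\HH_{k,\alpha}$ has the same charge as $\theta_{k,\alpha}$, namely $2-d+k+q_\alpha$.

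We assume that $q_\alpha\ge1$ for $\alpha\ne1$, and write $t$ for the coordinates with $q_\alpha=1$. The main example is the even part of the B-model state space of a compact connected Calabi--Yau $d$-fold $X$. There $q=(i+j)/2$ on $H^j(X,\wedge^iT_X)$.

\begin{cor}\label{cor-CY}
Let $d\ge3$. Every homogeneous tau-symmetric hierarchy is gauge equivalent to the one generated through \eqref{DR} by a unique Hamiltonian of the form
$$
\HH=\oint\Big(\theta_{1,1}(u)+\sum_{g\ge1}\hbar^gf_g(t)\,(v'')^g\Big).
$$
If $d>3$, then $f_g=0$ for all $g\ge2$.
\end{cor}

\begin{proof}
Let $\sigma_\lambda$ multiply a term of charge $c$ by $\lambda^{c-2+d}$. This is an automorphism of $\g$. The map $\HH_{k,\alpha}\mapsto\lambda^{-k-q_\alpha}\sigma_\lambda\HH_{k,\alpha}$ preserves hierarchies, gauge equivalence and normality. By the uniqueness in Theorem \ref{thm-main}, the normal form of a homogeneous hierarchy is homogeneous.

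So the coefficient of $\hbar^g$ in $\HH$ has $2g$ derivatives and charge $g+(g-1)(d-3)$. Take the homogeneous part of the density in Corollary \ref{cor-form}(1). The term $\hbar(v')^2$ has the wrong charge. A monomial of $P$ at $g$ loops has at most $g$ factors that are derivatives of $v$, since each uses at least two derivatives. Its other factors have charge at most $0$. Its charge is therefore at most $g$, with equality only for $(v'')^g$ times a monomial in $t$.
\end{proof}

Thus the critical dimension three of the topological string is already visible in the integrable system on $\Sigma$. For a threefold, a quantization is specified by one function on the moduli space in each genus, which is the shape of the free energies of \cite{BCOV}. We end with a comparison of the classical and quantum theories.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|}
\hline
Genus zero & All genera\\
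\hline
classical master equation & \eqref{MC} with the string equation\\
\hline
potential $F$ & normalized Hamiltonian $\HH$\\
\hline
WDVV equation & solvability of \eqref{DR}\\
\hline
one-point functions $\theta_{k,\alpha}$ & densities $G_{k,\alpha}$\\
\hline
topological recursion relation & \eqref{TRR}\\
\hline
\end{tabular}
\end{center}

\end{document}
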